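\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\tn}[1]{[\![#1]\!]}

\title[The quantum low-density limit]{The Boltzmann equation as the low-density limit of a quantum gas with vanishing decoherence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the nonlinear, spatially inhomogeneous Boltzmann equation with the exact quantum cross section from the many-body dynamics of a dilute gas in dimension~$3$. The particles interact through a repulsive potential of arbitrary strength and undergo a weak decoherence, which may vanish polynomially in the limit. The result holds for large data, on a fixed fraction of the mean free time that does not depend on the strength of the decoherence. The proof rests on trace norm estimates for clusters of particles. Decoherence acts as a diffusion in velocity and compensates the $3/2$ derivatives that are lost when two clusters merge.
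\end{abstract}

\maketitle

\section{Introduction}
A dilute gas of quantum particles is expected to obey the nonlinear Boltzmann equation, with the cross section of two-body quantum scattering. The formal arguments are old \cite{UU,Snider}, but the quantum counterpart of Lanford's theorem has remained open; see the reviews \cite{Spohn,BCEPrev}. We prove such a theorem for a gas exposed to a weak decoherence that disappears in the limit. Neither the potential nor the data have to be small.

We work in microscopic units, with $\hbar$ and the mass equal to $1$. The density matrix of $n$ particles in $\R^3$ solves the Lindblad equation
\begin{equation}\label{lindblad}
\begin{split}
&\partial_t\Gamma_n=\mathcal L_n\Gamma_n:=-i[H_n,\Gamma_n]-\frac{\nu}{2}\sum_{j=1}^n\sum_{a=1}^3[x_j^a,[x_j^a,\Gamma_n]],\\
&H_n=\frac12\sum_{j=1}^n|p_j|^2+\sum_{i<j}V(x_i-x_j),\qquad p_j=-i\nabla_{x_j}.
\end{split}
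\end{equation}
The double commutator is the standard model of decoherence \cite{JZ}. It describes independent white noise forces on the particles, and it acts on Wigner functions as $\frac\nu2\Delta_v$. Throughout the paper
\begin{equation}\label{hypV}
\begin{split}
&V\in C_c^\infty(\R^3)\ \mbox{is radial and non-increasing in }|x|,\\
&|\widehat V(q)|\le Ce^{-|q|^\kappa}\quad\mbox{for some }\kappa\in(0,1).
\end{split}
\end{equation}
An example is $A\exp(-1/(1-|x|^2))\,1_{|x|<1}$ with any $A>0$.

In the low-density scaling, the gas has density of order $\eps$, fills a region of size $1/\eps$, and is observed for times of order $1/\eps$. The mean number of particles and the strength of the noise are
\[
N=\eps^{-2},\qquad \nu=\eps\,\sigma^2 .
\]
The expected limit is
\begin{equation}\label{boltz}
\begin{split}
&\partial_tf+v\cdot\nabla_xf=Q(f,f)+\frac{\sigma^2}{2}\Delta_vf,\\
&Q(f,h)(v)=\int_{\R^3\times\mathbb S^2}B(\eta,\omega)\big(f(v')h(v_*')-f(v)h(v_*)\big)\,dv_*\,d\omega .
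\end{split}
\end{equation}
Here $\eta=(v-v_*)/2$ and $v',v'_*=(v+v_*)/2\pm|\eta|\omega$. The kernel is
\[
B(\eta,\omega)=2|\eta|\,\big|a(|\eta|\omega,\eta)\big|^2,
\]
where $a$ is the scattering amplitude of $-\Delta+V$. No Born approximation is made. For $\sigma=0$, \eqref{boltz} is the Boltzmann equation.

The classical problem is by now well understood. Short times were treated in \cite{Lanford,GST,PSS}. The whole lifespan of regular solutions was reached in \cite{DHM} for hard spheres, and in \cite{DJW,OAI} for potentials of finite range.

Much less is available for quantum particles. The linear Boltzmann equation for one particle among random obstacles was derived in \cite{EY} at weak coupling and in \cite{EE} at low density. For the interacting gas at weak coupling, we mention the conditional derivation \cite{CH} and the recent work \cite{MNST} on fermions. The closest earlier result is that of Benedetto, Castella, Esposito and Pulvirenti \cite{BCEP}. For $\nu=0$ and a small potential, they prove that a subseries of the perturbative expansion converges to the solution of \eqref{boltz}, and they identify the cross section with the Born series. The rest of the expansion is not controlled there. We know of no published derivation of \eqref{boltz} from a many-body quantum dynamics at low density.

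The difficulty can be seen on a single collision. For a classical particle, the probability of touching a partner placed at a uniformly distributed position is proportional to the volume of the support of $V$. For a quantum particle, $V$ acts on one side of the density matrix at a time. If the particle is coherent over a length $\ell$, the corresponding trace norm is larger by a factor $\ell^{3/2}$. This amounts to a loss of $3/2$ derivatives in velocity. Moreover, each collision emits a spherical wave whose coherence length grows with time.

Diffusion is known to absorb the loss of one derivative in mean-field hierarchies \cite{Lacker,JPS}, and Bresch, Jabin and Soler \cite{BJS} proved this for singular forces by weighted estimates that use only the diffusion in velocity. We need a smoothing effect of the same type. For free particles, the noise gives $\ell^{3/2}\simeq(\nu t)^{-3/4}$, which is integrable in time. The main new point is that this persists for interacting clusters. We obtain it from a Morawetz inequality and a renewal argument. We then show that the noise erases the excess $\ell^{3/2}$ shortly after each collision, so that the final constant does not depend on $\sigma$.

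Adding a noise that vanishes in the limit is a classical device in the derivation of hydrodynamics \cite{OVY}. We stress that our proof needs $\sigma\ge\eps^{1/2000}$. It does not settle the purely unitary case $\nu=0$.

Section~2 states the convergence result, Theorem~\ref{main}, and the cluster estimates behind it, Proposition~\ref{prop}. Section~3 contains the proofs, which are organized around the bilinear estimate of Lemma~\ref{key}.

\section{Main results}
\subsection{The convergence result}
We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms of operators. We write $\Op$ for the Weyl quantization and $W$ for the Wigner transform, normalized by $\Tr(X\Op\Phi)=\int\Phi\,WX$.

For $z=(x,v)$, let $\varphi_z$ be the projection on the Gaussian wave packet of width $\ell_0=\eps^{-1/4}$, position $x$ and momentum $v$. Given a probability density $f_0$ on $\R^6$, we take the Poisson state with Maxwell--Boltzmann statistics
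\begin{equation}\label{data}
\Gamma_n(0)=e^{-N}\gamma_0^{\otimes n},\qquad\gamma_0=\int\eps f_0(\eps x,v)\,\varphi_z\,dz .
\end{equation}
Note that $\Tr\gamma_0=N$. The marginals
\[
\rho_j(t)=N^{-j}\sum_{n\ge j}\frac1{(n-j)!}\Tr_{j+1,\dots,n}\Gamma_n(t)
\]
are positive and have trace $1$.

We fix $b>0$ such that $\int B(\eta,\omega)\,d\omega\le b$ for all $\eta$. Such a $b$ exists, as we recall in the proof of Lemma~\ref{collision}. The operator $Q$ is then bilinear on $L^1_vL^\infty_x$ with norm at most $2b$. If $f_0\le g(v)$ and $2bT\|g\|_{L^1}<1$, equation \eqref{boltz} has a unique mild solution $f^\sigma\in L^\infty([0,T];L^1_vL_x^\infty)$, given by the series \eqref{wild} below.

\begin{theorem}\label{main}
Assume \eqref{hypV}. Let $f_0$ be a compactly supported probability density with $f_0(x,v)\le g(v)$, and let $T>0$ satisfy
\begin{equation}\label{time}
b\,T\,\|g\|_{L^1}\le\frac1{400}.
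\end{equation}
Consider the solution to \eqref{lindblad}, \eqref{data} with
\[
\eps^{1/2000}\le\sigma_\eps\le1,\qquad\sigma_\eps\to\sigma_*\in[0,1]\quad\mbox{as }\eps\to0 .
\]
Then for every Schwartz function $\Phi$, setting $\Phi_\eps(x,v)=\Phi(\eps x,v)$,
\begin{equation}\label{conv}
\lim_{\eps\to0}\ \sup_{t\le T}\Big|\Tr\big(\rho_1(t/\eps)\Op\Phi_\eps\big)-\int\Phi\,f^{\sigma_*}(t)\,dx\,dv\Big|=0 .
\end{equation}
Moreover, for every $j$ and for $\eps$ small enough,
\begin{equation}\label{chaos}
\sup_{t\le T/\eps}\big\|\rho_j(t)-\rho_1(t)^{\otimes j}\big\|_1\le\frac{C_j}{N}.
\end{equation}
\end{theorem}

Condition \eqref{time} is a universal fraction of the mean free time, as in \cite{Lanford}. The case we care most about is the following.

\begin{corollary}
If $\sigma_\eps\to0$ and $\sigma_\eps\ge\eps^{1/2000}$, the limit in Theorem~\ref{main} solves the Boltzmann equation $\partial_tf+v\cdot\nabla_xf=Q(f,f)$ with the exact quantum cross section.
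\end{corollary}

\subsection{New estimates on the clusters}
Define the cluster operators $C_k(t)$, acting on $k$ particles, by
\[
e^{t\mathcal L_n}\gamma_0^{\otimes n}=\sum_{\pi}\bigotimes_{I\in\pi}C_I(t).
\]
The sum runs over the partitions $\pi$ of $\{1,\dots,n\}$, and $C_I$ is $C_{|I|}$ acting on the particles in $I$. Such expansions are standard; see \cite{Ruelle} at equilibrium, \cite{GS} for quantum dynamics and \cite{BGSS} for hard spheres. As in \cite{DHM}, we expand only to a logarithmic order. Set
\[
L=\log(1/\eps),\qquad K=\lceil10L\rceil ,
\]
and let $\widetilde\Gamma_n$ be $e^{-N}$ times the above sum, restricted to partitions whose blocks have at most $K$ elements.

\begin{proposition}\label{prop}
Under the assumptions of Theorem~\ref{main}, for $\eps$ small and $t\le T/\eps$,
\begin{align}
&\|C_k(t)\|_1\le C\,N\,k!\,4^{-k}\qquad\mbox{for }k\le K,\label{Ck}\\
&\sum_{n\ge0}\frac1{n!}\|\Gamma_n(t)-\widetilde\Gamma_n(t)\|_1\le\eps^7 .\label{approx}
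\end{align}
\end{proposition}

Thus the whole many-body state, and not only its marginals, is approximated in trace norm. We add a few comments.

\smallskip
$\bullet$ {\em Strong potentials.} We never expand in the interaction inside a cluster. It stays in the semigroup, which contracts the trace norm whatever the size of $V$.

\smallskip
$\bullet$ {\em Repulsion.} Monotonicity of $V$ gives the Morawetz inequality and excludes bound states. We do not treat attractive potentials.

\smallskip
$\bullet$ {\em Size of the noise.} The exponent $1/2000$ is not optimized. However the noise is essential for \eqref{Ck}, which we do not expect to hold when $\nu=0$.

\smallskip
$\bullet$ {\em Times and statistics.} Longer times, and Bose or Fermi statistics, are not covered.

\subsection{Our notion of solution; the free evolution}
For a graph $G$ on $\{1,\dots,k\}$, let $H_G$ be the Hamiltonian in which only the pairs of $G$ interact. Let $\beta$ be a Brownian motion in $\R^{3k}$ and $\xi(t)=\sqrt\nu\int_0^t\beta$. Let $U_G(t)$ be the unitary propagator of
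\begin{equation}\label{moving}
\frac12|p|^2+\sum_{ij\in G}V\big(x_i-x_j+\xi_i(t)-\xi_j(t)\big),
\end{equation}
followed by the phase space translation by $(\xi(t),\sqrt\nu\beta(t))$. By It\^o's formula,
\[
P_G(t)X=\E\big[U_G(t)XU_G(t)^*\big]
\]
is the semigroup of \eqref{lindblad} with Hamiltonian $H_G$. This is our definition of the solution. The semigroup preserves positivity, the trace and Schwartz kernels, and it contracts the trace norm. All computations below are made for Schwartz kernels and extended by density. We write $P,U$ for the complete graph and $P^0,U^0$ for the empty one.

We have $WP^0(t)=S(t)W$, where $S(t)$ is the semigroup of $-v\cdot\nabla_x+\frac\nu2\Delta_v$. It consists of free transport followed by a Gaussian convolution. In each pair of conjugate coordinates, the covariance is
\[
\nu\begin{pmatrix}t^3/3&t^2/2\\t^2/2&t\end{pmatrix}\ge\begin{pmatrix}R_t^2&0\\0&\ell_t^{-2}\end{pmatrix},\qquad R_t=\tfrac14(\nu t^3)^{1/2},\quad\ell_t=4(\nu t)^{-1/2}.
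\]
This has two consequences.

\smallskip
(F1) $P^0(t)X$ is the average of an operator $X'$ over Gaussian translations of variance $R_t^2$ in position and $\ell_t^{-2}$ in momentum. Here $\|X'\|_1\le\|X\|_1$, and $X'\ge0$ if $X\ge0$.

\smallskip
(F2) If $\nu t^2\ge8$, the Gaussian with these variances and centre $\zeta\in\R^6$ is the Wigner function of a state $G^t_\zeta$, and $(2\pi)^{-3}\int G^t_\zeta\,d\zeta=1$. Hence $\|S(t)WX\|_{L^1}\le\|X\|_1$. Conversely, for any finite measure $\mu$,
\[
W^{-1}S(t)\mu=\int\bigotimes_lG^t_{\zeta_l}\,\mu'(d\zeta)\qquad\mbox{with }\|\mu'\|\le\|\mu\| .
\]
For such Gaussian decompositions in the theory of decoherence, see \cite{DK,HRR}.

\section{Proof of the main results}
From now on $\eps$ is small, $k\le K$, and all times are at most $2T/\eps$. We choose $D$ such that $f_0$ is supported in $\{|x|,|v|\le D\}$, and we may assume $g=0$ for $|v|>D$. Constants depend only on $V,f_0,g,b,T$. We write $\nn$ for any quantity that is $O(e^{-cL^3})$ for some $c>0$. The assumption on $\sigma_\eps$ gives
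\[
\nu\le\eps\le\nu^{0.999}.
\]
We use the time scales
\[
\tau_0=\nu^{-1/6},\quad\tau_1=\nu^{-0.45},\quad\theta=\nu^{-0.48},\quad\tau_2=\nu^{-2/3},\quad\tau_3=\nu^{-0.995}.
\]

\subsection{The quantum and classical hierarchies}
For $z=(z_1,\dots,z_k)$ put $\varphi_z=\bigotimes_j\varphi_{z_j}$ and
\begin{equation}\label{mobius}
c_k(t;z)=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\,P_\pi(t)\varphi_z .
\end{equation}
Here $\pi$ is identified with the graph of pairs lying in the same block. By M\"obius inversion,
\begin{equation}\label{Cc}
C_k(t)=\int c_k(t;z)\prod_j\eps f_0(\eps x_j,v_j)\,dz .
\end{equation}
Set $\cV_{ij}X=-i[V(x_i-x_j),X]$. Then $c_1(t)=P^0(t)\varphi_z$, and for $k\ge2$,
\begin{equation}\label{hier}
c_k(t)=\sum_{\{I,I'\}}\ \sum_{i\in I,\,j\in I'}\int_0^tP(t-s)\,\cV_{ij}(c_I\otimes c_{I'})(s)\,ds ,
\end{equation}
where $\{I,I'\}$ runs over the partitions of $\{1,\dots,k\}$ into two blocks.

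For a function $\mu$ on $\R^{6k}$, let
\[
\cQ_{ij}\mu=\delta(x_i-x_j)\int B\big(\tfrac{v_i-v_j}2,\omega\big)\big(\mu(\dots,v_i',\dots,v_j',\dots)-\mu\big)\,d\omega .
\]
The classical clusters $m_k(t;z)$ are defined by $m_1=S(t)\delta_z$ and by \eqref{hier} with $S$ and $\cQ_{ij}$ in place of $P$ and $\cV_{ij}$.

Both families are covariant under a common translation of the positions. Let $\cZ_k$ be the set of $z$ with $x_1=0$ and $|x_i-x_j|\le2D/\eps$ for all $i,j$. We equip it with the measure $\eps^{k-1}\prod_jg(v_j)\,dz$, whose mass is at most $e^{CL^2}$. For a family of operators indexed by $z$, we denote by $\|\cdot\|$ the integral of the trace norm. For a family of measures we use the total variation instead. From \eqref{Cc},
\begin{equation}\label{Ccnorm}
\|C_k(t)\|_1\le CN\|c_k(t)\| .
\end{equation}

Fix $\{I,I'\}$, $i\in I$ and $j\in I'$. Let $X^y$ denote $X$ with the particles of $I'$ translated by $y$. Up to a common translation, a point of $\cZ_k$ is given by a point of $\cZ_I\times\cZ_{I'}$ and by some $|y|\le2D/\eps$. The measure on $\cZ_k$ is dominated by the product measure times $\eps\,dy$. For families depending on $y$, the norm $\|\cdot\|$ includes the integral $\eps\int_{|y|\le2D/\eps}dy$.

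By Fubini's theorem, $\cQ_{ij}\mu^y$ is defined for almost every $y$ when $\mu\in L^1$, and
\begin{equation}\label{Qbound}
\int_{\R^3}\|\cQ_{ij}\mu^y\|_{TV}\,dy\le2b\,\|\mu\|_{L^1}.
\end{equation}
We also recall the identity
\begin{equation}\label{cayley}
\frac12\sum_{l=1}^{k-1}\binom kl\,l^{\,l-1}(k-l)^{k-l-1}=(k-1)\,k^{k-2}.
\end{equation}
By induction, these give
\begin{equation}\label{mk}
\|m_k(t)\|\le k^{k-2}\|g\|_{L^1}^k(2b\eps t)^{k-1},
\end{equation}
even without the restriction on $|x_i-x_j|$ in $\cZ_k$.

\subsection{The key technical lemma}
We need a norm that measures how far a trajectory $F$ is from a free one. Let $t_n=n\theta$, $\Delta F(0)=F(0)$, and
\[
\Delta F(s)=F(s)-P^0(s-t_{n-1})F(t_{n-1})\qquad\mbox{for }t_{n-1}<s\le t_n .
\]
Define
\[
\begin{split}
&\mathsf A_t(F)=\sum_{t_n\le t}\|P^0(\tau_2)\Delta F(t_n)\|,\\
&\mathsf B_t(F)=\|F(0)\|+\sum_{n\ge1}\ \sup_{t_{n-1}<s\le\min(t_n,t)}\|\Delta F(s)\|,\\
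&\tn F_t=\sup_{s\le t}\|F(s)\|+\mathsf A_t(F)+\nu^{0.01}\,\mathsf B_t(F).
\end{split}
\]
Since $P^0$ factorizes, $\tn{F\otimes F'}_t\le\tn F_t\tn{F'}_t$.

\begin{lemma}\label{key}
Let $F=c_I\otimes c_{I'}$ and $J(t)=\int_0^tP(t-s)\cV_{ij}F^y(s)\,ds$. Then for $t\le T/\eps$,
\[
\tn J_t\le4b\,\eps\int_0^t\tn F_s\,ds+\nu^{1/5000}\,\tn F_t+\nn .
\]
\end{lemma}

The proof uses four estimates, which we state now and prove in subsection~\ref{tech}. Let $m=\lceil L^5\rceil$ and $\Lambda=L^A$, with $A$ large depending on $\kappa$. Put
\[
h_0=1+\frac{|p|^2}{2\Lambda},\qquad\sN(X)=\|h_0^mXh_0^m\|_1 .
\]
We write $u=x_i-x_j$, and $\phi(u-u')X$ for the operator whose kernel is that of $X$ multiplied by $\phi(u-u')$.

We call $X$ {\em tame} if it is a linear combination of operators $P^0(t')P_G(t)\varphi_z$ with $|x_l|\le C/\eps$ and $|v_l|\le D$ for all $l$, the sum of the moduli of the coefficients being at most $e^{CL^2}$. Fix $\chi\in C_c^\infty(\R^3)$ with $0\le\chi\le1$ and $\chi=1$ on the unit ball.

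\begin{lemma}[A priori bounds]\label{apriori}
For all $X$ and $G$,
\[
\sN(P_G(t)X)+\sN(\cV_{ij}X)\le C\,\sN(X).
\]
There is $r=L^C\nu^{-1/3}$ such that every tame $X$ satisfies
\[
\sN(X)\le e^{CL^2},\qquad\big\|\big(1-\chi(\tfrac{u-u'}r)\big)X\big\|_1\le\nn .
\]
\end{lemma}

\begin{lemma}[Cost of a merger]\label{merge}
For $\phi$ in the Schwartz class and $\varrho\ge1$,
\[
\int_{\R^3}\big\|\cV_{ij}\big(\phi(\tfrac{u-u'}\varrho)X\big)^y\big\|_1\,dy\le C_\phi\,\varrho^{3/2}\|X\|_1 .
\]
In particular, for $0<t\le\tau_3$,
\begin{equation}\label{smoothing}
\int_{\R^3}\|\cV_{ij}(P^0(t)X)^y\|_1\,dy\le C(\nu t)^{-3/4}\|X\|_1 .
\end{equation}
\end{lemma}

\begin{lemma}[Dispersion of a cluster]\label{disp}
Let
\[
\sD(X)=\sum_{0\le t_n\le T/\eps}\ \sup_{s\le\theta}\big\|(P(s)-P^0(s))P(t_n)X\big\|_1 .
\]
Then
\[
\begin{split}
\sD(X)&\le3\|X\|_1+2^{-m}\eps^{-C}\sN(X),\\
\sD(P(\theta)X)&\le\nu^{0.007}\|X\|_1+2^{-m}\eps^{-C}\sN(X).
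\end{split}
\]
\end{lemma}

\begin{lemma}[One collision]\label{collision}
Let $E=P^0(t)Z$ with $t\ge\tau_3$. There are trace class operators $Y_y$ such that for all $s\ge\tau_0$,
\begin{align}
&\int_{\R^3}\big\|P(s)\cV_{ij}E^y-P^0(s)Y_y\big\|_1\,dy\le\nu^{1/20}\|Z\|_1,\label{coll1}\\
&\int_{\R^3}\big\|S(\tau_2/2)\big(WY_y-\cQ_{ij}WE^y\big)\big\|_{L^1}\,dy\le\nu^{1/20}\|Z\|_1 .\label{coll2}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{key}]
For $s\ge\tau_3$, let $s_*$ be the largest $t_n\le s-\tau_3$ and set
\[
E(s)=P^0(s-s_*)F(s_*).
\]
Set $E(s)=0$ for $s<\tau_3$. For $s$ not on the grid,
\begin{equation}\label{split}
F(s)-E(s)=\Delta F(s)+\sum_{s-\tau_3<t_n<s}P^0(s-t_n)\Delta F(t_n).
\end{equation}
By \eqref{mobius}, the operators $F(s)$, $E(s)$ and $\Delta F(s)$ are tame. Hence, whenever we apply Lemma~\ref{disp} below, the term containing $\sN$ contributes $\nn$.

For a source $X$ and a time $s$, let $J_{X,s}(t)=1_{t>s}P(t-s)X$. The interval of the grid containing $s$ contributes at most $\|X\|$ to $\mathsf B_t$. The later intervals are controlled by Lemma~\ref{disp}. For our sources, therefore,
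\begin{equation}\label{crude}
\mathsf B_t(J_{X,s})\le4\|X\|+\nn,\qquad\tn{J_{X,s}}_t\le9\|X\|+\nn .
\end{equation}

\smallskip\noindent
1) {\em The recent part $F-E$.} We apply Lemmas~\ref{apriori} and \ref{merge} to $\Delta F(s)$, with $\varrho=r$, and we apply \eqref{smoothing} to the sum in \eqref{split}. When $s-t_n>\tau_2$, we first write $P^0(s-t_n)=P^0(s-t_n-\tau_2)P^0(\tau_2)$. Integration in $s$ gives
\[
\begin{split}
\int_0^t\|\cV_{ij}(F-E)^y(s)\|\,ds\le{}&C\eps\big(\theta r^{3/2}+\nu^{-3/4}\tau_2^{1/4}\big)\mathsf B_t(F)\\
&+C\eps\,\nu^{-3/4}\tau_3^{1/4}\,\mathsf A_t(F)+\nn .
\end{split}
\]
Since $\eps\le\nu^{0.999}$, the first coefficient is at most $L^C\nu^{0.019}$ and the second is at most $C\nu^{1/4000}$. Thus
\begin{equation}\label{young}
\int_0^t\|\cV_{ij}(F-E)^y(s)\|\,ds\le C\nu^{1/4000}\tn F_t+\nn .
\end{equation}
By \eqref{crude}, the contribution of $F-E$ to $\tn J_t$ obeys the same bound.

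\smallskip\noindent
2) {\em The old part $E$.} Let $X_s=\cV_{ij}E^y(s)$. By \eqref{smoothing} with time $\tau_3$,
\begin{equation}\label{old}
\|X_s\|\le C\eps\,\nu^{-0.004}\tn F_s .
\end{equation}
Let $Y$ be given by Lemma~\ref{collision}. By (F2), $\|P^0(\tau_2)Y_y\|_1\le\|S(\tau_2/2)WY_y\|_{L^1}$ and $\|WE(s)\|_{L^1}\le\|F(s_*)\|_1$. So \eqref{Qbound}, \eqref{coll1} and \eqref{coll2} give
\begin{equation}\label{sharp}
\begin{split}
&\|P^0(\tau_2)Y\|\le(2b+\nu^{1/20})\,\eps\,\tn F_s,\\
&\|P(s')X_s-P^0(s')Y\|\le\nu^{1/20}\eps\,\tn F_s\qquad\mbox{for }s'\ge\tau_0 .
\end{split}
\end{equation}
We now bound the three terms in the norm of $J^{\rm old}=\int J_{X_s,s}\,ds$.

For $\|J^{\rm old}(t')\|$ with $t'\le t$, we use \eqref{sharp} when $t'-s\ge\tau_2$ and \eqref{old} otherwise. This gives
\[
2b\eps\int_0^t\tn F_s\,ds+C\nu^{1/20}\tn F_t .
\]

By \eqref{crude} and \eqref{old}, we have $\nu^{0.01}\mathsf B_t(J^{\rm old})\le C\nu^{0.006}\tn F_t+\nn$.

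For $\mathsf A_t$, let $t_n$ be the first grid point after $s$, and let $s'=t_n-s$. The increments of $J_{X_s,s}$ at $t_n$ and $t_{n+1}$ are
\[
P(s')X_s\qquad\mbox{and}\qquad P(s'+\theta)X_s-P^0(\theta)P(s')X_s .
\]
If $s'\ge\tau_0$, then by \eqref{sharp} they contribute at most $(2b+4\nu^{1/20})\eps\tn F_s$ in total. The times $s$ with $s'<\tau_0$ have measure at most $C\tau_0/(\eps\theta)$, and for these we use \eqref{old}. By the second bound of Lemma~\ref{disp}, all later increments add up to at most $\nu^{0.007}\|X_s\|+\nn$. Hence
\[
\mathsf A_t(J^{\rm old})\le2b\eps\int_0^t\tn F_s\,ds+C\nu^{0.003}\tn F_t+\nn .
\]
Adding the three bounds to that of the first step proves the lemma.
\end{proof}

\subsection{Proof of technical results}\label{tech}

\begin{proof}[Proof of Lemma~\ref{apriori}]
1) {\em Momenta.} Conjugation by $e^{iq\cdot u}$ changes $h_0$ by a factor at most $(1+|q|/\sqrt\Lambda)^2$. For $A$ large, $(1+|q|/\sqrt\Lambda)^{2m}\le e^{|q|^\kappa/2}$. Hence \eqref{hypV} gives
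\[
\|h_0^lV(u)h_0^{-l}\|\le C\qquad\mbox{for }|l|\le m ,
\]
which proves the bound on $\cV_{ij}$.

Let $h=1+H_G/\Lambda$. The last estimate shows that $\|h_0^lhh_0^{-l-1}-1\|\le Ck^2/\Lambda$ for $0\le l<m$. Multiplying these operators, we find
\begin{equation}\label{equiv}
\|h^lh_0^{-l}\|+\|h_0^lh^{-l}\|\le4\qquad\mbox{for }0\le l\le m .
\end{equation}
For a coordinate $x^a$ we have $[x^a,h]=ip^a/\Lambda$ and $[x^a,[x^a,h]]=-1/\Lambda$. So $h^{-m}[x^a,[x^a,h^{2m}]]h^{-m}$ consists of $2m$ terms $-\Lambda^{-1}h^{-1}$ and at most $4m^2$ terms
\[
-\Lambda^{-2}\,(h^{-l}p^ah^{l-1})(h^{l'-1}p^ah^{-l'}),\qquad -m<l,l'\le m .
\]
By \eqref{equiv}, each bracket has norm at most $C\sqrt\Lambda$. Therefore
\[
\frac d{dt}\E\|h^mU_G(t)\psi\|^2\le\frac{C\nu km^2}{\Lambda}\,\E\|h^mU_G(t)\psi\|^2 .
\]
Gronwall's lemma and \eqref{equiv} give $\E\|h_0^mU_G(t)\psi\|^2\le C\|h_0^m\psi\|^2$. The bound on $\sN(P_G(t)X)$ follows from the Cauchy--Schwarz inequality and the singular value decomposition of $h_0^mXh_0^m$. Finally $h_0^{2m}\le\exp(m|p|^2/\Lambda)$, so that $\sN(\varphi_z)\le C$.

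\smallskip\noindent
2) {\em Coherence length.} It suffices to treat a state $X(t)$ obtained from $\varphi_z$ by $P_G$ followed by $P^0$. Let $\mathsf u=[u^a,\cdot\,]$ and $\mathsf w=[p_i^a-p_j^a,\cdot\,]$. These are commuting self-adjoint operators on the Hilbert--Schmidt class. The commutator of $\mathsf u$ with the generator is $\mathsf w$, whatever the graph. Hence
\[
\frac12\frac d{dt}\|\mathsf u^mX\|_2^2\le m\,\|\mathsf u^mX\|_2\,\|\mathsf u^{m-1}\mathsf wX\|_2-\frac\nu4\|\mathsf u^{m+1}X\|_2^2 .
\]
The first step gives $\|\mathsf w^mX\|_2\le(C\sqrt\Lambda)^m$, and $\|X\|_2\le1$. By H\"older's inequality for the joint spectral measure, $\lambda=\|\mathsf u^mX\|_2^{1/m}$ satisfies
\[
\lambda'\le C\sqrt\Lambda-\frac{\nu}{4m}\lambda^3,\qquad\lambda(0)\le C\sqrt m\,\ell_0 .
\]
Thus $\lambda\le r/4$ for a suitable $r=L^C\nu^{-1/3}$. Chebyshev's inequality then shows that $X'=(1-\chi((u-u')/r))X$ satisfies $\|X'\|_2\le3\cdot2^{-m}$.

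It remains to pass to the trace norm. The second moments of $x$ and $p$ in the state $X$ are at most $\eps^{-C}$. Writing $\chi$ as a Fourier integral, we get
\[
\||x|X'\|_1+\||p|X'\|_1\le\eps^{-C}.
\]
With $M=e^{L^3}$, we have $\|1_{|x|\le M}1_{|p|\le M}\|_2\le e^{CL^4}$. Therefore
\[
\|X'\|_1\le e^{CL^4}\|X'\|_2+\eps^{-C}/M\le\nn .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{merge}]
We may translate $V$ instead of $X$. By linearity and by taking adjoints, it suffices to treat left multiplication by $V(u-y)$, with $X=|\psi\rangle\langle\psi'|$. Let $w(s)=\langle s/\varrho\rangle^{-2}$. The function
\[
V(s)\,\phi\big((s-s')/\varrho\big)/w(s')
\]
has compact support in $s$, and all its $s$-derivatives are bounded uniformly in $s'$ and $\varrho\ge1$. We expand it as a Fourier integral in $s$ and set $s=u-y$, $s'=u'-y$. This gives
\[
\big\|V(u-y)\,\phi(\tfrac{u-u'}\varrho)X\big\|_1\le C\,\|1_{\operatorname{supp}V}(u-y)\psi\|\,\|w(u-y)\psi'\| .
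\]
We conclude by the Cauchy--Schwarz inequality in $y$, since $\|w\|_{L^2}=C\varrho^{3/2}$.

By (F1), $P^0(t)X=e^{-|u-u'|^2/4\ell_t^2}X''$ with $\|X''\|_1\le\|X\|_1$. This gives \eqref{smoothing}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{disp}]
1) {\em Morawetz inequality.} Let $1_{ij}$ be the indicator of $x_i-x_j\in\operatorname{supp}V$. For a state $\rho$, put
\[
\cM(\rho;t)=\int_0^t\sum_{i<j}\Tr\big(1_{ij}P(s)\rho\big)\,ds ,
\]
and define $\cM^0$ in the same way with $P^0$. We use a multiplier of the type introduced in \cite{Lavine,CKSTT}:
\[
\mathcal A=\sum_{i<j}\langle x_i-x_j\rangle,\qquad M=\tfrac12(\nabla\mathcal A\cdot p+p\cdot\nabla\mathcal A).
\]
Since $M$ is linear in $p$, the noise does not affect its mean. Moreover
\[
\begin{split}
i[H_k,M]={}&p\cdot\nabla^2\mathcal A\,p+15\sum_{i<j}\langle x_i-x_j\rangle^{-7}\\
&-\sum_{i<j}\nabla V(x_i-x_j)\cdot(\nabla_i\mathcal A-\nabla_j\mathcal A).
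\end{split}
\]
We have $\nabla_i\mathcal A=\sum_l\frac{x_i-x_l}{\langle x_i-x_l\rangle}$, so convexity gives $(x_i-x_j)\cdot(\nabla_i\mathcal A-\nabla_j\mathcal A)\ge0$. As $V$ is non-increasing, all three contributions are non-negative.

The mean energy grows at the rate $3k\nu/2$, and the potential energy lies in $[0,Ck^2]$. Hence
\begin{equation}\label{morawetz}
\cM(\rho;t)+\cM^0(\rho;t)\le L^C\qquad\mbox{whenever }\Tr(|p|^2\rho)\le C\Lambda .
\end{equation}

\smallskip\noindent
2) {\em Comparison with the free flow.} Drive $U$ and $U^0$ by the same noise. Then
\[
\frac d{dt}\langle U^0\psi,U\psi\rangle=-i\sum_{i<j}\langle U^0\psi,V(x_i-x_j)U\psi\rangle ,
\]
so that $\E\|U(t)\psi-U^0(t)\psi\|^2\le2\|V\|_\infty(\cM\cM^0)^{1/2}$. The same holds if $\psi$ is a random vector produced by an earlier evolution $\mathcal E$, equal to $P(s)$ or $P^0(s)$. Thus, for $X=|\psi\rangle\langle\psi'|$ with unit vectors,
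\begin{equation}\label{compare}
\sup_{s'\le t}\|(P(s')-P^0(s'))\mathcal EX\|_1\le C\sum_{\rho}\big(\cM(\mathcal E\rho;t)\,\cM^0(\mathcal E\rho;t)\big)^{1/4},
\end{equation}
where $\rho$ takes the two values $|\psi\rangle\langle\psi|$ and $|\psi'\rangle\langle\psi'|$.

Let $\Pi=1_{|p|^2\le2\Lambda}$. Then $\|X-\Pi X\Pi\|_1\le2^{1-m}\sN(X)$, and \eqref{morawetz} applies to the singular vectors of $\Pi X\Pi$. In the rest of this proof we write $\lesssim$ for an inequality that holds up to an additive term $2^{-m}\eps^{-C}\sN(X)$. We set $\delta=L^C\nu^{0.0075}$.

We draw two conclusions from \eqref{compare}. First, let $n_0=\lfloor\theta/\tau_1\rfloor$. By \eqref{morawetz}, the quantities $\cM(P(l\tau_1)\rho;\tau_1)$ for $l<n_0$ add up to at most $L^C$. Since $n_0^{-1/4}\le C\nu^{0.0075}$, H\"older's inequality gives
\begin{equation}\label{quiet}
\frac1{n_0}\sum_{l=0}^{n_0-1}\big\|(P(\tau_1)-P^0(\tau_1))P(l\tau_1)X\big\|_1\lesssim\delta\|X\|_1 .
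\end{equation}
Second, (F1) gives
\[
\cM^0(P^0(\tau_1+t_n)\rho;\theta)\le Ck^2\theta R_{\tau_1+t_n}^{-3}\le Ck^2\nu^{0.045}(1+n)^{-9/2}.
\]
The fourth roots of these numbers are summable, so
\begin{equation}\label{spread}
\sum_{t_n\le T/\eps}\ \sup_{s\le\theta}\big\|(P(s)-P^0(s))P^0(\tau_1+t_n)X\big\|_1\lesssim\delta\|X\|_1 .
\end{equation}

\smallskip\noindent
3) {\em Renewal.} For each $l<n_0$, write
\[
P(\theta)=P(\theta-(l+1)\tau_1)\,P(\tau_1)\,P(l\tau_1).
\]
We average over $l$. We replace the middle factor by $P^0(\tau_1)$ using \eqref{quiet}. We then replace the left factor by the free one, using the term $n=0$ of \eqref{spread}. This gives
\[
P(\theta)X=P^0(\tau_1)X'+X'',\qquad\|X'\|_1\le\|X\|_1,\quad\|X''\|_1\lesssim2\delta\|X\|_1 .
\]
By Lemma~\ref{apriori}, $\sN(X')+\sN(X'')\le C\sN(X)$.

Let $Z=P^0(\tau_1)X'$ and $Z_l=(P(\theta)-P^0(\theta))P^0(t_l)Z$. Then
\[
P(t_n)Z=P^0(t_n)Z+\sum_{l<n}P(t_{n-l-1})Z_l .
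\]
By \eqref{spread}, it follows that
\[
\sD(Z)\lesssim\delta\|X\|_1+\sum_l\sD(Z_l),\qquad\sum_l\|Z_l\|_1\lesssim\delta\|X\|_1 .
\]
Suppose now that $\sD(X)\lesssim\alpha\|X\|_1$ for all $X$, with $\alpha\le C/\eps$. The previous bounds give, with a larger exponent $C$ in $\lesssim$,
\[
\sD(P(\theta)X)\lesssim\delta(1+3\alpha)\|X\|_1 .
\]
Since $\sD(X)\le2\|X\|_1+\sD(P(\theta)X)$, we may replace $\alpha$ by $2+\delta(1+3\alpha)$. The assumption is trivially true for $\alpha=C/\eps$. After $200$ iterations we reach $\alpha\le3$, and one more step gives the second claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{collision}]
Let $h=-\Delta+V$ on $L^2(\R^3_u)$, let $\eta=-i\nabla_u$, and let $\Omega$ be the strong limit of $e^{ith}e^{it\Delta}$ as $t\to+\infty$. Since $V\ge0$, the operator $h$ has no eigenvalue and no resonance at zero. We use two classical results.

By \cite{Ikebe}, $\Omega$ is unitary, and the Fourier transform of $\Omega^*\psi$ at $\eta$ is $(2\pi)^{-3/2}\langle\psi_\eta,\psi\rangle$, where
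\begin{equation}\label{LS}
\psi_\eta=e^{i\eta\cdot u}+(|\eta|^2+\Delta-i0)^{-1}V\psi_\eta .
\end{equation}
By \cite{Yajima}, $\Omega^*$ is bounded on $L^1(\R^3)$. In particular $\psi_\eta$ is bounded, uniformly in $\eta$.

\smallskip\noindent
1) {\em Reduction to one relative particle.} We apply both parts of (F2) with time $\tau_3/2$. They show that $E$ is an integral of products $\bigotimes_lG_{\zeta_l}$ against a measure of total variation at most $\|Z\|_1$. The parameters of these Gaussian states are $R\simeq\nu^{-0.9925}$ and $\ell\simeq\nu^{-0.0025}$. It suffices to treat one such product.

In the variables $u=x_i-x_j$ and $(x_i+x_j)/2$, the state $G_{\zeta_i}\otimes G_{\zeta_j}^y$ factorizes. So do $P^0$, $S$, and the semigroup $P_{ij}$ in which only the pair $ij$ interacts. The relative Hamiltonian is $h$. The relative state $G$ has kernel
\[
\gamma\big(\tfrac{u+u'}2-u_0\big)\,e^{i\eta_0\cdot(u-u')}\,e^{-|u-u'|^2/4\ell^2}.
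\]
Here $\gamma$ is a centred Gaussian density of width $\sqrt2R$, and integration in $y$ is integration in $u_0$. The Wigner function of $G$ is $\gamma(u-u_0)\phi(\eta)$, with $\phi$ a Gaussian density. Let
\[
X_0=-i(2\pi)^3[V,\phi(\eta)] .
\]
The trace norm of a kernel with fixed compact support in $u$ is controlled by its $H^2_uL^2_{u'}$ norm. Conjugating by $e^{i\eta_0\cdot u}$ to remove $\eta_0$, we obtain
\begin{equation}\label{X0}
\begin{split}
&\|\langle u\rangle^2X_0\langle u\rangle^2\|_1\le C\ell^{7/2},\\
&\int\big\|-i[V,G]-\gamma(u_0)X_0\big\|_1\,du_0\le C\ell^{5/2}/R .
\end{split}
\end{equation}
We define $Y_y$ by replacing $G$ with $\gamma(u_0)\,\Omega^*X_0\Omega$ in $E^y$.

We next replace $P(s)$ by $P_{ij}(s)$. Every pair other than $ij$ contains a particle $l\notin\{i,j\}$. Under $P_{ij}$, this particle stays in a product with the others, and its position density is at most $CR^{-3}$. By the Cauchy--Schwarz inequality, multiplication by the potential of this pair costs $CR^{-3/2}$ in trace norm. Duhamel's formula and \eqref{X0} then bound the error, integrated in $y$, by
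\[
Ck^2\eps^{-1}R^{-3/2}\ell^{7/2}\le\nu^{2/5}.
\]

\smallskip\noindent
2) {\em Scattering.} By \eqref{X0}, $X_0$ is a combination of operators $|\psi\rangle\langle\psi'|$ with $\|\langle u\rangle^2\psi\|,\|\langle u\rangle^2\psi'\|\le1$. The coefficients have total modulus at most $C\ell^{7/2}$. For such a vector, $\|\Omega^*\psi\|_{L^1}\le C$. The free dispersive estimate gives
\begin{equation}\label{decay}
\|V(\cdot+\xi)e^{it\Delta}\Omega^*\psi\|\le Ct^{-3/2}\qquad\mbox{uniformly in }\xi\in\R^3 .
\end{equation}
In particular, $\widetilde\psi=e^{-i\tau_0\Delta}e^{-i\tau_0h}\psi$ satisfies $\|\widetilde\psi-\Omega^*\psi\|\le C\tau_0^{-1/2}$.

In the frame \eqref{moving}, the relative motion is given by the propagator $\widetilde U$ of $-\Delta+V(u+\xi(t))$, where $\E|\xi(t)|\le C(\nu t^3)^{1/2}$. We compare it with $e^{-ith}$ up to time $\tau_0$ and use \eqref{decay} afterwards. For $s\ge\tau_0$ this yields
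\[
\E\big\|\widetilde U(s)\psi-e^{is\Delta}\Omega^*\psi\big\|\le C\big(\nu^{1/2}\tau_0^{5/2}+\tau_0^{-1/2}\big)\le C\nu^{1/12}.
\]
Since $\ell^{7/2}\nu^{1/12}\le\nu^{0.07}$, this proves \eqref{coll1}.

\smallskip\noindent
3) {\em The cross section.} The momentum density of $\Omega^*X_0\Omega$ is
\[
q(\eta)=(2\pi)^{-3}\langle\psi_\eta,X_0\psi_\eta\rangle=2\operatorname{Im}\langle V\psi_\eta,\phi(-i\nabla)\psi_\eta\rangle .
\]
Let $\mathsf t(\eta')=\int e^{-i\eta'\cdot u}V\psi_\eta\,du$. The function $\overline{\psi_{-\eta}}$ is the outgoing scattering solution and $V$ is radial. Hence $|\mathsf t(\eta')|=4\pi|a(\eta',\eta)|$ for $|\eta'|=|\eta|$. Inserting \eqref{LS}, we find
\[
q(\eta)=-2\phi(\eta)\operatorname{Im}\mathsf t(\eta)+\int B(\eta,\omega)\,\phi(|\eta|\omega)\,d\omega .
\]
The same computation with $\phi=1$ gives zero, because $\langle V\psi_\eta,\psi_\eta\rangle$ is real. This is the optical theorem $\int B\,d\omega=2\operatorname{Im}\mathsf t(\eta)$, and it shows that $b$ can be taken finite. Therefore
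\[
q(\eta)=\int B(\eta,\omega)\big(\phi(|\eta|\omega)-\phi(\eta)\big)\,d\omega .
\]
In other words, $\cQ_{ij}$ replaces the relative factor of $WE^y$ by $\gamma(u_0)\,\delta(u)\,q(\eta)$.

\smallskip\noindent
4) {\em Localization.} We prove \eqref{coll2} by duality. Let $|\Phi|\le1$ and $\Psi=S(\tau_2/2)^*\Phi$, in the relative variables. Each $u$-derivative of $\Psi$ costs $C\nu^{1/2}$, and each $\eta$-derivative costs $C\nu^{-1/6}$. Write
\[
\Psi(u,\eta)-\Psi(0,\eta)=u\cdot\Psi_1(u,\eta),\qquad\Psi_1=\int_0^1\nabla_u\Psi(su,\eta)\,ds .
\]
By the theorem of Calder\'on and Vaillancourt \cite{CV}, the Weyl quantization of a symbol with bounded derivatives of all orders is bounded on $L^2$. After a dilation it gives $\|\Op\Psi\|\le C$ and $\|\Op\Psi_1\|\le C\nu^{1/2}$. We also have
\[
\Op(u\cdot\Psi_1)=\tfrac12\big(u\cdot\Op\Psi_1+\Op\Psi_1\cdot u\big).
\]
Next,
\[
\frac d{dt}\,e^{ith}(u-2t\eta)e^{-ith}=2t\,e^{ith}\,\nabla V\,e^{-ith},
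\]
so $\|u\widetilde\psi\|\le C\tau_0^2$. Replacing $\Omega^*\psi$ and $\Omega^*\psi'$ by $\widetilde\psi$ and $\widetilde\psi'$, we conclude that
\[
\Big|\Tr\big(\Omega^*X_0\Omega\,\Op\Psi\big)-\int q(\eta)\Psi(0,\eta)\,d\eta\Big|\le C\ell^{7/2}\big(\tau_0^{-1/2}+\nu^{1/2}\tau_0^2\big).
\]
The right side is at most $C\nu^{0.07}$. The other factors of the Wigner function are probability densities, so \eqref{coll2} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
Let $M=3\|g\|_{L^1}$ and $\lambda(t)=5b(\eps t+T)$. We claim that
\begin{equation}\label{induct}
\tn{c_k}_t\le k^{k-2}M^k\lambda(t)^{k-1}\qquad\mbox{for }k\le K,\ t\le T/\eps .
\end{equation}
This holds for $k=1$, because $c_1$ evolves freely. Assume it for all smaller indices. By \eqref{hier}, Lemma~\ref{key} and \eqref{cayley},
\[
\tn{c_k}_t\le(k-1)k^{k-2}M^k\Big(4b\eps\int_0^t\lambda(s)^{k-2}\,ds+\nu^{1/5000}\lambda(t)^{k-2}\Big)+\nn .
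\]
The integral term is at most $4/5$ of the claimed bound. Since $k\le K$, the other two terms are $o(1)$ times that bound, uniformly in $k$. This proves \eqref{induct}. By \eqref{time},
\begin{equation}\label{geom}
\frac{\tn{c_k}_t}{k!}\le C\big(30e\,bT\|g\|_{L^1}\big)^{k-1}\le C4^{-k},
\end{equation}
and \eqref{Ck} follows from \eqref{Ccnorm}.

For \eqref{approx} we use Ruelle's algebra \cite{Ruelle}. Sequences of symmetric trace class operators form a commutative Banach algebra for
\[
(X*Y)_n=\sum_{I\subset\{1,\dots,n\}}X_I\otimes Y_{I^c},\qquad|X|=\sum_n\frac{\|X_n\|_1}{n!}.
\]
Differentiate the definition of $\widetilde\Gamma$ and use \eqref{hier}. The interactions between two blocks cancel whenever their union has at most $K$ elements. What remains is
\[
(\partial_t-\mathcal L)\widetilde\Gamma=-\mathcal R*\widetilde\Gamma ,
\]
where $\mathcal R_k=0$ for $k\le K$, and for $k>K$,
\[
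\mathcal R_k=\sum_{\{I,I'\}:\ |I|,|I'|\le K}\ \sum_{i\in I,\,j\in I'}\cV_{ij}(C_I\otimes C_{I'}).
\]
By \eqref{Ck},
\[
\int_0^{T/\eps}|\mathcal R|\,dt\le C\eps^{-1}N^2K^44^{-K}\le\eps^8 .
\]
The exact evolution is a contraction, $|\Gamma(t)|=1$, and $\widetilde\Gamma(0)=\Gamma(0)$. Hence
\[
|\widetilde\Gamma(t)-\Gamma(t)|\le\int_0^t|\mathcal R|\,\big(1+|\widetilde\Gamma-\Gamma|\big)\,ds ,
\]
and Gronwall's lemma gives \eqref{approx}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
\noindent 1) {\em Propagation of chaos.} Let $\widetilde\rho_j$ be the marginals of $\widetilde\Gamma$. By \eqref{Ck},
\[
\sum_n\frac{2^n}{n!}\big(\|\Gamma_n\|_1+\|\widetilde\Gamma_n\|_1\big)\le e^{CN}.
\]
So the terms with $n>C'N$ contribute at most $C_je^{-N}$ to $\rho_j-\widetilde\rho_j$ if $C'$ is large. For the other terms we use \eqref{approx}. This gives $\|\rho_j-\widetilde\rho_j\|_1\le C_j\eps^7$.

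Since $\Tr C_1=N$ and $\Tr C_k=0$ for $k\ge2$, summing over the blocks that do not meet $\{1,\dots,j\}$ cancels the factor $e^{-N}$. Thus
\[
\widetilde\rho_j=N^{-j}\sum_\pi\bigotimes_{I\in\pi}\omega_I,\qquad\omega_l=\sum_{k=l}^K\frac{\Tr_{l+1,\dots,k}C_k}{(k-l)!},
\]
where $\pi$ runs over the partitions of $\{1,\dots,j\}$. By \eqref{Ck}, $\|\omega_l\|_1\le C_lN$. The partition into singletons gives $\widetilde\rho_1^{\otimes j}$, and every other partition contributes $O(1/N)$. This proves \eqref{chaos}.

\smallskip\noindent
2) {\em Comparison of the two hierarchies.} We now fix $k$ and let constants depend on it. We claim that
\begin{equation}\label{ek}
e_k:=\sup_{t\le T/\eps}\big\|S(\tau_2)\big(Wc_k(t)-m_k(t)\big)\big\|\le C_k\,\nu^{1/5000}.
\end{equation}
The function $W\varphi_z$ is a Gaussian of widths $\ell_0$ and $1/\ell_0$ around $z$. Therefore
\[
e_1\le C\big(\ell_0/R_{\tau_2}+\ell_{\tau_2}/\ell_0\big)\le C\nu^{1/20}.
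\]

For $k\ge2$, consider one term of \eqref{hier} and split $F=c_I\otimes c_{I'}$ as in the proof of Lemma~\ref{key}. By (F2) and \eqref{young}, the part $F-E$ contributes at most $C_k\nu^{1/4000}$.

For the part $E$, Lemma~\ref{collision} allows us to replace $S(\tau_2)WP(t-s)\cV_{ij}E^y(s)$ by
\[
S(\tau_2+t-s)\,\cQ_{ij}WE^y(s)
\]
when $t-s\ge\tau_0$, with a total error $C_k\nu^{1/20}$. By \eqref{old} and \eqref{Qbound}, the times with $t-s<\tau_0$ contribute less than this on both sides.

For $s\ge\tau_3$ we have $WE(s)=S(s-s_*)WF(s_*)$, with $\tau_2\le s-s_*\le2\tau_3$. The classical hierarchy gives
\[
\|m_I(s)-S(s-s_*)m_I(s_*)\|\le C_k\,\eps\tau_3 .
\]
Hence
\[
\|WE(s)-(m_I\otimes m_{I'})(s)\|\le C_k\big(e_{|I|}+e_{|I'|}+\eps\tau_3\big).
\]
The times $s<\tau_3$ contribute $C_k\eps\tau_3$ to the classical term. Using \eqref{Qbound} and $\eps\tau_3\le\nu^{0.004}$, we obtain \eqref{ek} by induction on $k$.

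\smallskip\noindent
3) {\em Identification of the limit.} Let $M_k$ be obtained from $m_k$ as $C_k$ is obtained from $c_k$ in \eqref{Cc}. Define $f_k^\sigma$ by
\[
\eps f^\sigma_k(\eps t,\eps x_1,v_1)=\frac1{(k-1)!}\int M_k(t)\,dx_2\,dv_2\cdots dx_k\,dv_k .
\]
We integrate the classical hierarchy over the particles $2,\dots,k$. The terms with $1\notin\{i,j\}$ vanish, because collisions conserve mass. Among the others, there are $\binom{k-1}{l-1}(k-l)$ equal terms in which the block containing $1$ has size $l$. Let $S^\sigma$ be the semigroup of $-v\cdot\nabla_x+\frac{\sigma^2}2\Delta_v$. We find
\begin{equation}\label{wild}
f_1^\sigma(t)=S^\sigma(t)f_0,\qquad f_k^\sigma(t)=\int_0^tS^\sigma(t-s)\sum_{l=1}^{k-1}Q(f^\sigma_l,f^\sigma_{k-l})(s)\,ds .
\end{equation}
By induction, the norms of $f_k^\sigma(t)$ in $L^1$ and in $L^1_vL^\infty_x$ are at most $C(2b\|g\|_{L^1}t)^{k-1}$. So $\sum_kf^\sigma_k$ is the mild solution $f^\sigma$.

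The map $(\sigma,t)\mapsto S^\sigma(t)$ is strongly continuous on $L^1$. The operator $Q$ is bounded into $L^1$ when one argument is in $L^1$ and the other in $L^1_vL^\infty_x$. Hence each $f_k^\sigma$, and therefore $f^\sigma$, is continuous in $\sigma\in[0,1]$ with values in $C([0,T];L^1)$.

Recall that $\widetilde\rho_1=N^{-1}\sum_{k\le K}\Tr_{2,\dots,k}C_k/(k-1)!$. We use \eqref{ek} for each fixed $k$, and \eqref{mk} and \eqref{geom} for the tail of the series. This gives
\[
\sup_{t\le T}\Big|\Tr\big(\rho_1(t/\eps)\Op(S(\tau_2)^*\Phi_\eps)\big)-\int\big(S^{\sigma_\eps}(\eps\tau_2)^*\Phi\big)\,f^{\sigma_\eps}(t)\,dx\,dv\Big|\longrightarrow0 .
\]
Finally $\eps\tau_2\to0$, so the Fourier transform of $S^{\sigma_\eps}(\eps\tau_2)^*\Phi-\Phi$ tends to zero in $L^1$. This norm controls both the supremum of that function and the operator norm of $\Op(S(\tau_2)^*\Phi_\eps-\Phi_\eps)$. Together with the continuity in $\sigma$, this yields \eqref{conv}. \qed

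\begin{thebibliography}{99}
\bibitem{BCEP} D.~Benedetto, F.~Castella, R.~Esposito, M.~Pulvirenti, Some considerations on the derivation of the nonlinear quantum Boltzmann equation II: the low density regime. {\em J. Stat. Phys.} 124 (2006).
\bibitem{BCEPrev} D.~Benedetto, F.~Castella, R.~Esposito, M.~Pulvirenti, A short review on the derivation of the nonlinear quantum Boltzmann equations. {\em Commun. Math. Sci.} 5, suppl.~1 (2007).
\bibitem{BGSS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond, S.~Simonella, Cluster expansion for a dilute hard sphere gas dynamics. {\em J. Math. Phys.} 63 (2022).
\bibitem{BJS} D.~Bresch, P.-E.~Jabin, J.~Soler, A new approach to the mean-field limit of Vlasov--Fokker--Planck equations. {\em Anal. PDE} 18 (2025).
\bibitem{CV} A.~P.~Calder\'on, R.~Vaillancourt, On the boundedness of pseudo-differential operators. {\em J. Math. Soc. Japan} 23 (1971).
\bibitem{CH} X.~Chen, J.~Holmer, The derivation of the Boltzmann equation from quantum many-body dynamics. arXiv:2312.08239.
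\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$. {\em Comm. Pure Appl. Math.} 57 (2004).
\bibitem{DHM} Y.~Deng, Z.~Hani, X.~Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics. arXiv:2408.07818.
\bibitem{DJW} Y.~Deng, N.~Jiang, Y.~Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials. arXiv:2611.20208.
\bibitem{DK} L.~Di\'osi, C.~Kiefer, Exact positivity of the Wigner and P-functions of a Markovian open system. {\em J. Phys. A} 35 (2002).
\bibitem{EE} D.~Eng, L.~Erd\H os, The linear Boltzmann equation as the low density limit of a random Schr\"odinger equation. {\em Rev. Math. Phys.} 17 (2005).
\bibitem{EY} L.~Erd\H os, H.-T.~Yau, Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation. {\em Comm. Pure Appl. Math.} 53 (2000).
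\bibitem{GST} I.~Gallagher, L.~Saint-Raymond, B.~Texier, {\em From Newton to Boltzmann: hard spheres and short-range potentials}. EMS, 2013.
\bibitem{GS} V.~I.~Gerasimenko, V.~O.~Shtyk, Evolution of correlations of quantum many-particle systems. {\em J. Stat. Mech.} (2008).
\bibitem{HRR} F.~Hern\'andez, D.~Ranard, C.~J.~Riedel, Classical correspondence beyond the Ehrenfest time for open quantum systems with general Lindbladians. {\em Comm. Math. Phys.} 406 (2025).
\bibitem{Ikebe} T.~Ikebe, Eigenfunction expansions associated with the Schroedinger operators and their applications to scattering theory. {\em Arch. Rational Mech. Anal.} 5 (1960).
\bibitem{JPS} P.-E.~Jabin, D.~Poyato, J.~Soler, Mean-field limit of non-exchangeable systems. {\em Comm. Pure Appl. Math.} 78 (2025).
\bibitem{JZ} E.~Joos, H.~D.~Zeh, The emergence of classical properties through interaction with the environment. {\em Z. Phys. B} 59 (1985).
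\bibitem{Lacker} D.~Lacker, Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions. {\em Probab. Math. Phys.} 4 (2023).
\bibitem{Lanford} O.~E.~Lanford, Time evolution of large classical systems. {\em Lecture Notes in Phys.} 38, Springer, 1975.
\bibitem{Lavine} R.~Lavine, Commutators and scattering theory I: repulsive interactions. {\em Comm. Math. Phys.} 20 (1971).
\bibitem{MNST} P.~S.~Madsen, P.~T.~Nam, H.~Spohn, M.-B.~Tran, On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas. arXiv:2605.13499.
\bibitem{OVY} S.~Olla, S.~R.~S.~Varadhan, H.-T.~Yau, Hydrodynamical limit for a Hamiltonian system with weak noise. {\em Comm. Math. Phys.} 155 (1993).
\bibitem{OAI} OpenAI, The Boltzmann--Grad limit for stable radial potentials on regular kinetic intervals. Preprint, github.com/openai/math, 2026.
\bibitem{PSS} M.~Pulvirenti, C.~Saffirio, S.~Simonella, On the validity of the Boltzmann equation for short range potentials. {\em Rev. Math. Phys.} 26 (2014).
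\bibitem{Ruelle} D.~Ruelle, {\em Statistical mechanics: rigorous results}. Benjamin, 1969.
\bibitem{Snider} R.~F.~Snider, Quantum-mechanical modified Boltzmann equation for degenerate internal states. {\em J. Chem. Phys.} 32 (1960).
\bibitem{Spohn} H.~Spohn, Kinetic equations from Hamiltonian dynamics: Markovian limits. {\em Rev. Mod. Phys.} 52 (1980).
\bibitem{UU} E.~A.~Uehling, G.~E.~Uhlenbeck, Transport phenomena in Einstein--Bose and Fermi--Dirac gases. I. {\em Phys. Rev.} 43 (1933).
\bibitem{Yajima} K.~Yajima, The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators. {\em J. Math. Soc. Japan} 47 (1995).
\end{thebibliography}

\end{document}
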